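\documentclass[11pt,oneside,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bx}{\mathbf{x}}

\begin{document}

\title{On the greatest prime factor and the $S$-part of Markov numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11D25; Secondary 11J87, 11J06}
\keywords{Markov numbers, greatest prime factor, $S$-part, Schmidt Subspace Theorem}

\begin{abstract}
Let $S$ be a set of $s\geq 1$ primes. We prove that at most $C^s$ Markov numbers have all their prime factors in $S$, where $C$ is an absolute constant. In particular, the greatest prime factor of a Markov number tends to infinity. This settles the question left open by Corvaja and Zannier \cite{CZ06}, who treated the product of two members of a Markov triple. We also prove that, for every $\varepsilon>0$, the $S$-part of $m(9m^2-4)$ is at most $m^{1/2+\varepsilon}$ for all but finitely many Markov numbers $m$. The proofs use the Subspace Theorem and an elementary gap principle.
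\end{abstract}

\maketitle

\section{Introduction}

For a positive integer $n$ and a finite set $S$ of primes, the \emph{$S$-part} of $n$ is
$$
[n]_S:=\prod_{p\in S}p^{\operatorname{ord}_p(n)}.
$$
A \emph{Markov triple} is a solution $(x,y,z)$ in integers $1\leq x\leq y\leq z$ of
\begin{equation}\label{markov}
x^2+y^2+z^2=3xyz.
\end{equation}
The entries $1,2,5,13,29,34,89,169,\ldots$ of these triples are the \emph{Markov numbers}. Each of them is the largest entry of some triple. We refer to \cite{aigner} for their history.

Little is known about the factorization of Markov numbers. Bourgain, Gamburd and Sarnak \cite{BGS} showed that almost all of them are composite. In 2006, Corvaja and Zannier \cite{CZ06} proved the following: \emph{the greatest prime factor of the product of two members of a Markov triple tends to infinity with that product.} The same question for a single Markov number was left open. Equivalently, one asks whether only finitely many Markov numbers are composed of primes from a given finite set.

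Our first result answers this question, with a bound that depends only on the number of primes.

\begin{theorem}\label{thm1}
There is an effectively computable absolute constant $C$ with the following property. For every set $S$ of $s\geq 1$ primes, at most $C^s$ Markov triples $(x,y,z)$ satisfy
\begin{equation}\label{large}
[z]_S\geq z^{19/20}.
\end{equation}
In particular, at most $C^s$ Markov numbers have all their prime factors in $S$.
\end{theorem}

The following consequences are immediate.

\begin{corollary}\label{cor}
The greatest prime factor of a Markov number $m$ tends to infinity with $m$. At most $C$ powers of any one prime are Markov numbers. The product of any $N$ distinct Markov numbers has at least $\log N/\log C$ distinct prime factors.
\end{corollary}

If we ask only for finiteness, then the exponent in \eqref{large} can be lowered to any number above $1/2$. We can also include the discriminant $9m^2-4$ of the Markov form attached to $m$.

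\begin{theorem}\label{thm2}
Let $S$ be a finite set of primes and let $\varepsilon>0$. Then all but finitely many Markov numbers $m$ satisfy
$$
[m(3m-2)(3m+2)]_S\leq m^{1/2+\varepsilon}.
$$
In particular, the greatest prime factors of $3m-2$ and of $3m+2$ also tend to infinity.
\end{theorem}

For arbitrary integers $m$, the $p$-adic Thue--Siegel--Roth theorem gives the exponent $1+\varepsilon$ in this inequality; see \cite{BEG}. That exponent says nothing about the greatest prime factor of any one of the three factors. We halve it by using the fact that the sections $z=0$ and $z=\pm2/3$ of the surface \eqref{markov} split into pairs of lines conjugate over $\Q(i)$.

Vojta's conjecture \cite{vojta} predicts that $1/2$ can be replaced by $0$ in Theorem \ref{thm2}. Our method does not reach this, and it gives no bound for the size of the exceptions. Proofs of Vojta's conjecture were announced in December 2026 \cite{alpoge,openai}. We have not examined them and we do not use them. If confirmed, they will supersede Theorem \ref{thm2} and give another proof of the first assertion of Corollary \ref{cor}. The bound in Theorem \ref{thm1} is uniform in the primes of $S$, and we know of no deduction of it from Vojta's conjecture.

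\section{Preliminaries}

For each prime $p$ we fix an embedding of $\overline{\Q}$ in $\overline{\Q}_p$, and we normalize the absolute value by $|p|_p=1/p$. We write $|\cdot|_\infty$ for the complex absolute value and $\|\cdot\|$ for the Euclidean norm. An integer vector is \emph{primitive} if its coordinates have greatest common divisor $1$.

We use the following quantitative form of the Subspace Theorem of Schmidt and Schlickewei. It is the case $K=\Q$ of the main theorem of \cite{evertse}.

\begin{theorem}[Evertse]\label{subspace}
Let $n\geq2$ and $0<\delta<1$. Let $T$ be a finite set of places of $\Q$ containing $\infty$. For $v\in T$, let $L_{1,v},\ldots,L_{n,v}$ be linearly independent linear forms in $n$ variables. Suppose that each form has height at most $H$ and coefficients in a number field of degree at most $D$. Then the primitive vectors $\bx\in\Z^n$ with $\|\bx\|\geq H$ and
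$$
\prod_{v\in T}\prod_{j=1}^n|L_{j,v}(\bx)|_v<\|\bx\|^{-\delta}\prod_{v\in T}|\det(L_{1,v},\ldots,L_{n,v})|_v
$$
lie in at most $(2^{60n^2}\delta^{-7n})^{|T|}\log(4D)\log\log(4D)$ proper subspaces of $\Q^n$.
\end{theorem}

For Theorem \ref{thm2} we also need a special case of the lower bounds for $p$-adic linear forms in logarithms; see \cite{yu}.

\begin{theorem}\label{baker}
Let $\lambda,\alpha$ be non-zero algebraic numbers and let $p$ be a prime. There is $c>0$ such that $|\lambda^n-\alpha|_p\geq|n|^{-c}$ for all integers $n$ with $|n|\geq2$ and $\lambda^n\neq\alpha$.
\end{theorem}

We now collect some facts about a Markov triple $(x,y,z)$. Its entries are pairwise coprime \cite{aigner}. Put
$$
z':=3xy-z,\qquad w:=3xz-2y.
$$
Equation \eqref{markov} can be written in either of the forms
\begin{equation}\label{identities}
x^2+y^2=zz',\qquad w^2+4x^2=(9x^2-4)z^2.
\end{equation}
By the first form, $z'>0$, the number $z$ is not divisible by $4$, and every odd prime factor of $z$ is congruent to $1$ modulo $4$. Since $3xyz\leq3z^2$, we have
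\begin{equation}\label{sizes}
xy\leq z<3xy,\qquad x\leq z^{1/2},\qquad x^2z'\leq\frac{2x^2y^2}{z}\leq2z,\qquad 0<w<3xz.
\end{equation}
These inequalities also hold for real solutions with $1\leq x\leq y\leq z$. If $(x,y)\neq(1,1)$, then the polynomial $T^2-3xyT+x^2+y^2$ is negative at $T=y$. Hence a Markov triple with $z\geq5$ is determined by $x$ and $y$.

Next we recall the Farey labelling of the Markov tree; see \cite{aigner,bowditch}. The polynomial $M=X^2+Y^2+Z^2-3XYZ$ is irreducible, since its discriminant with respect to $Z$ is not a square. As $(v,v')$ runs through the bases of $\Z^2$, the sets $\{\pm v,\pm v',\pm(v+v')\}$ form the vertices of a trivalent tree. Two vertices are adjacent when they share two pairs, and the vertices containing a given pair form a connected subgraph. Start from
$$
m_{(0,1)}=X,\qquad m_{(-1,1)}=Y,\qquad m_{(1,0)}=Z,
$$
and, on crossing an edge, replace the third entry by the other root of $M$. This defines an element $m_v=m_{-v}$ of $\Z[X,Y,Z]/(M)$ for every primitive $v\in\Z^2$. For every basis $(v,v')$ we have $M(m_v,m_{v'},m_{v+v'})=0$ and
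\begin{equation}\label{vieta}
m_{v+v'}+m_{v-v'}=3m_vm_{v'},\qquad m_{v+v'}\,m_{v-v'}=m_v^2+m_{v'}^2.
\end{equation}
By the first relation, $X,Y,Z$ are polynomials with integer coefficients in $m_v$, $m_{v'}$, $m_{v+v'}$. We extend the notation to all non-zero vectors by putting $m_{dv}:=m_v^d$ for $v$ primitive and $d\geq1$.

Part (i) of the next lemma is a form of the familiar comparison of the Markov tree with the Euclidean algorithm; compare \cite{zagier}.

\begin{lemma}\label{functions}
Let $v=(a,b)$ be a non-zero vector in $\Z^2$.
\begin{enumerate}
\item[(i)] At every real solution of \eqref{markov} with $1\leq x\leq y\leq z$, the value of $m_v$ is positive and
$$
\log m_v(x,y,z)=|a\log z+b\log x|+O_v(1).
$$
\item[(ii)] The element $m_v$ is represented by a polynomial in $\Z[X,Y,Z]$ whose total degree in $X$ and $Y$ is at most $|b|$.
\item[(iii)] As $v$ runs through the non-zero vectors up to sign, the elements $m_v$ are linearly independent modulo $M$.
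\end{enumerate}
\end{lemma}

\begin{proof}
In (i) and (ii) we may assume that $v$ is primitive.

(i) For the three initial vectors this follows from $xy\leq z<3xy$. It passes from a vertex of the tree to its neighbours by the second relation in \eqref{vieta}, because
$$
|\alpha+\beta|+|\alpha-\beta|=2\max\{|\alpha|,|\beta|\}
$$
for all real numbers $\alpha,\beta$.

(ii) We may assume that $b\geq0$, and we use induction on $b$. The case $b=0$ is clear. The case $b=1$ follows from $m_{(a+1,1)}+m_{(a-1,1)}=3Zm_{(a,1)}$. If $b\geq2$, write $v=v_1+v_2$, where $(v_1,v_2)$ is a basis whose second coordinates $b_1,b_2$ are positive. Then $m_v=3m_{v_1}m_{v_2}-m_{v_1-v_2}$, and $b_1$, $b_2$, $|b_1-b_2|$ are all less than $b$.

(iii) For large $t$, take $x=t$ and $y=t^{\sqrt2}$, and let $z$ be the larger root of \eqref{markov}. By (i), the value of $m_v$ has order of magnitude $t^{|a(1+\sqrt2)+b|}$. Distinct pairs $\pm v$ give distinct exponents.
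\end{proof}

\section{Key lemmas for the proofs of Theorems \ref{thm1} and \ref{thm2}}

The first lemma is the gap principle behind the uniformity in Theorem \ref{thm1}. Congruences modulo the square of a Markov number also appear in work on the uniqueness conjecture for prime powers, for instance in \cite{langtan}. Here the largest entries of the two triples may differ.

\begin{lemma}\label{gap}
Let $(x_1,y_1,z_1)$ and $(x_2,y_2,z_2)$ be distinct Markov triples with $5\leq z_1\leq z_2$. Let $g$ be an odd positive integer dividing $z_1$, $z_2$ and $x_1y_2-x_2y_1$. Then
$$
g<3z_2^{10/11}.
$$
\end{lemma}

\begin{proof}
Let $z_j'$ and $w_j$ be attached to the two triples as in Section 2. Note that $g$ is coprime to $6x_1y_1x_2y_2$.

\smallskip
\noindent{\bf Claim 1.} We have $g^4z_1'z_2'<36z_2^4$.
\smallskip

By \eqref{identities}, the residues $r_j=w_j/(2x_j)$ are square roots of $-1$ modulo $g^2$. Modulo $g$ we have $r_j\equiv-y_j/x_j$, so $r_1\equiv r_2\pmod g$. Thus $r_1+r_2$ is invertible, and $r_1^2\equiv r_2^2$ gives $r_1\equiv r_2\pmod{g^2}$. Therefore $g^2$ divides
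$$
\Delta:=w_1x_2-w_2x_1.
$$

Suppose that $\Delta=0$. Then $w_1/x_1=w_2/x_2$, and \eqref{identities} gives
\begin{equation}\label{same}
(9-4/x_1^2)z_1^2=(9-4/x_2^2)z_2^2.
\end{equation}
The reduced denominator of $w_j/x_j$ is $x_j$ or $x_j/2$. So either $x_1=x_2$, or $\{x_1,x_2\}=\{x,2x\}$ for some integer $x$. In the first case $z_1=z_2$ and $w_1=w_2$, so the triples coincide. In the second case \eqref{same} shows that $(9x^2-1)(9x^2-4)$ is a square. The two factors are coprime, so $9x^2-1$ is a square, which is impossible modulo $3$.

Hence $\Delta\neq0$, and \eqref{sizes} gives $g^2\leq|\Delta|<3z_2x_1x_2$. The claim follows on squaring and using $x_j^2z_j'\leq2z_2$.

\smallskip
\noindent{\bf Claim 2.} We have $g^3\leq4z_2^2(z_1'z_2')^2$.
\smallskip

Put $\zeta_j=x_j+iy_j$, and let $\mathfrak a$ be the ideal $(g,\zeta_1)$ of $\Z[i]$. It is the kernel of the homomorphism $\Z[i]\to\Z/g\Z$ sending $i$ to $-x_1/y_1$, so it has norm $g$. It contains $\zeta_2$, because $x_1/y_1\equiv x_2/y_2\pmod g$. It is coprime to $\overline{\mathfrak a}$, because $\mathfrak a+\overline{\mathfrak a}$ contains $g$ and $2x_1$. Consider
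$$
E:=z_2'\zeta_1^2-z_1'\zeta_2^2\in\mathfrak a^2.
$$
From $3x_jy_j=z_j+z_j'$ we get
$$
3\operatorname{Im}E=2(z_2'z_1-z_1'z_2)\equiv0\pmod g.
$$
Hence $\overline E=E-2i\operatorname{Im}E$ lies in $\mathfrak a$. It follows that $E\in\mathfrak a^2\overline{\mathfrak a}$, so $g^3$ divides $|E|^2$.

If $E=0$, then $\zeta_1$ and $\zeta_2$, which lie in the first quadrant, have the same argument. By coprimality $(x_1,y_1)=(x_2,y_2)$, and the triples coincide. So $E\neq0$. Since $|\zeta_j|^2=z_jz_j'$, we have $|E|\leq2z_2z_1'z_2'$, and the claim follows.

\smallskip
Together the claims give
$$
g^{11}\leq4z_2^2(g^4z_1'z_2')^2<5184\,z_2^{10}<3^{11}z_2^{10}.\qedhere
$$
\end{proof}

The next two lemmas concern the inequality
\begin{equation}\label{bad}
[z(9z^2-4)]_S>z^{1/2+\varepsilon},
\end{equation}
where $S$ and $\varepsilon>0$ are fixed. We apply the Subspace Theorem to a space of functions filtered by order of vanishing along a curve, as in the method of Corvaja and Zannier \cite{CZ04}. The space is spanned by the $m_v$ with $v$ in a long thin strip, whose direction is chosen so that all these functions take small values.

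\begin{lemma}\label{degenerate}
Let $\mathcal B$ be an infinite set of Markov triples satisfying \eqref{bad}. Then there is a non-zero polynomial $G\in\Z[X,Z]$ such that $G(x,z)=0$ for infinitely many $(x,y,z)\in\mathcal B$.
\end{lemma}

\begin{proof}
We regard $\mathcal B$ as a sequence with $z\to\infty$, and we pass to subsequences freely. Implied constants do not depend on the triple.

Any two of $z$, $3z-2$, $3z+2$ have greatest common divisor at most $4$. For $p\in S$, let $u_p$ be one of these three numbers with the largest $p$-adic valuation. We may assume that the choice is the same for all triples, and that the limits
$$
\theta=\lim\frac{\log x}{\log z},\qquad \eta_p=\lim\frac{-\log|u_p|_p}{\log z}
$$
exist. Let $S_1$ be the set of $p\in S$ with $\eta_p>0$. By \eqref{bad},
\begin{equation}\label{eta}
\sum_{p\in S_1}\eta_p\geq\frac12+\varepsilon.
\end{equation}
Choose a positive integer $W$ with $(\frac12+\varepsilon)(2W-1)>W$. Then choose a positive integer $R$ so large that
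\begin{equation}\label{kappa}
\kappa:=\Bigl(\frac12+\varepsilon\Bigr)\bigl(R(2W^2-W)-16W^3\bigr)-RW^2>0.
\end{equation}

The set
$$
I=\{(a,b)\in\Z^2:\ 1\leq b\leq R,\ -W<a+\theta b\leq W\}
$$
has $n=2WR$ elements. To each triple we attach the vector
$$
\bx=\bigl(m_v(x,y,z)\bigr)_{v\in I}\in\Z^n.
$$
It is primitive, because two consecutive coordinates with $b=1$ belong to a common Markov triple.

For fixed $b$, the numbers $a+\theta b$ with $(a,b)\in I$ are $j+\phi$ for $-W\leq j<W$, with some $\phi\in(0,1]$. The sum of their absolute values is $W^2$. Hence Lemma \ref{functions}(i) gives
\begin{equation}\label{arch}
\prod_{v\in I}m_v(x,y,z)=z^{RW^2+o(1)},\qquad \|\bx\|\leq z^{W+o(1)}.
\end{equation}
In particular $\|\bx\|\to\infty$.

Represent each $m_v$, for $v\in I$, by a polynomial as in Lemma \ref{functions}(ii). Let $V$ be the span of these polynomials over $\Q(i)$. By Lemma \ref{functions}(iii), it has dimension $n$.

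\smallskip
\noindent{\bf Claim.} Let $p\in S_1$. After passing to a subsequence, there are subspaces $V\supseteq V_1\supseteq V_2\supseteq\cdots$ such that
$$
\dim V_k\geq n-kR-2k^2,
$$
and $|f(x,y,z)|_p\ll_{f,k}|u_p|_p^k$ for every $f\in V_k$.
\smallskip

Write $u=u_p$, so that $|u|_p\to0$. By \eqref{markov},
\begin{equation}\label{sqrt}
(2x-3yz)^2=(9z^2-4)y^2-4z^2.
\end{equation}
If $u=z$, then $|y|_p=1$ for all large triples. In this case we put $Z(U)=U$ and
$$
\Phi(Y,U)=\frac32YU\pm iY\Bigl(1-\frac94U^2+\frac{U^2}{Y^2}\Bigr)^{1/2}.
$$
If $u=3z-2e$ with $e\in\{1,-1\}$, we put $Z(U)=(U+2e)/3$ and
$$
\Phi(Y,U)=\frac32YZ(U)\pm iZ(U)\Bigl(1-\frac{9U(U+4e)Y^2}{4(U+2e)^2}\Bigr)^{1/2}.
$$
In both cases the binomial series gives an expansion $\Phi=\sum_{j\geq0}c_j(Y)U^j$. Here $c_j$ is a Laurent polynomial over $\Q(i)$ with exponents in $[-j,2j+1]$, and negative exponents occur only in the first case. Moreover $|c_j(y)|_p\leq c^{j+1}$, with a constant $c$ independent of $j$ and of the triple. So the series converges $p$-adically at $(y,u)$ for all large triples. By \eqref{sqrt}, we have $x=\Phi(y,u)$ for one choice of the sign, and we may assume that this choice is constant.

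Let $V_k$ consist of those $f\in V$ for which the formal series $f(\Phi(Y,U),Y,Z(U))$ is divisible by $U^k$. Truncating $\Phi$ modulo $U^k$ changes its value at $(y,u)$ by $O(|u|_p^k)$. This gives the required estimate for $f\in V_k$.

Every $f\in V$ has total degree at most $R$ in $X$ and $Y$. So the coefficient of $U^j$ in $f(\Phi(Y,U),Y,Z(U))$ is a Laurent polynomial in $Y$ with exponents in $[-j,R+2j]$. The codimension of $V_k$ is therefore at most
$$
\sum_{j=0}^{k-1}(R+3j+1)\leq kR+2k^2.
$$
This proves the claim.

\smallskip
For $p\in S_1$, choose a basis of $V$ that contains a basis of each of $V_1,\ldots,V_{2W}$. Expressing it in terms of the $m_v$ gives linearly independent linear forms $L_{1,p},\ldots,L_{n,p}$ over $\Q(i)$. Since
$$
\sum_{k=1}^{2W}\dim V_k\geq\sum_{k=1}^{2W}(2WR-kR-2k^2)\geq R(2W^2-W)-16W^3,
$$
the claim yields
$$
\prod_{j=1}^n|L_{j,p}(\bx)|_p\ll|u_p|_p^{\,R(2W^2-W)-16W^3}.
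$$
At the infinite place we take the coordinate forms. By \eqref{eta}, \eqref{kappa} and \eqref{arch},
$$
\prod_{\nu\in S_1\cup\{\infty\}}\ \prod_{j=1}^n|L_{j,\nu}(\bx)|_\nu\leq z^{-\kappa+o(1)}.
$$
Thus Theorem \ref{subspace} applies to all large triples, with $\delta=\min\{1/2,\kappa/(2W)\}$. We obtain a non-trivial integral linear combination $f$ of the $m_v$, $v\in I$, which vanishes at infinitely many triples of $\mathcal B$.

By Lemma \ref{functions}(iii), the irreducible polynomial $M$ does not divide $f$. So the resultant $G$ of $M$ and $f$ with respect to $Y$ is non-zero, and it has the required property.
\end{proof}

\begin{lemma}\label{curves}
Let $G\in\Z[X,Z]$ be non-zero. Then only finitely many Markov triples with $G(x,z)=0$ satisfy \eqref{bad}.
\end{lemma}

\begin{proof}
Suppose that there are infinitely many. Again we pass to subsequences freely. At each triple, the largest monomial of $G$ is within a bounded factor of another monomial of $G$. Hence we may assume that $a\log z+b\log x$ is bounded, for a fixed primitive vector $v=(a,b)$. By Lemma \ref{functions}(i), the positive integer $m_v(x,y,z)$ is bounded. We may assume that it has a constant value $q$.

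Complete $v$ to a basis $(v,v')$, and let $r,t$ be the values of $m_{v'},m_{v+v'}$. Then $z$ is a fixed polynomial in $r$ and $t$, and
$$
(r-\lambda t)(r-\lambda^{-1}t)=-q^2,\qquad\text{where }\lambda=\frac{3q+\sqrt{9q^2-4}}2.
$$
The number $\lambda$ is a unit of infinite order in the real quadratic field $K=\Q(\lambda)$. The integers of $K$ of norm $-q^2$ therefore fall into finitely many classes modulo powers of $\lambda$. So we may assume that
$$
r-\lambda t=\mu\lambda^n,\qquad r-\lambda^{-1}t=\mu'\lambda^{-n},
$$
where $\mu,\mu'\in K$ are fixed and $n$ tends to $+\infty$ or to $-\infty$.

It follows that $z$ is a fixed Laurent polynomial in $\lambda^n$. As $z\to\infty$, we get $z\gg\lambda^{|n|}$. We also have $z(9z^2-4)=F(\lambda^n)\neq0$ for a fixed Laurent polynomial $F$ over $K$. Factor $F$ over $\overline{\Q}$, and apply Theorem \ref{baker} to each non-zero root and each $p\in S$. Since $|\lambda|_p=1$, this gives
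$$
[z(9z^2-4)]_S\ll|n|^c\ll(\log z)^c
$$
for some constant $c$. This contradicts \eqref{bad}.
\end{proof}

\section{Proofs}

\noindent{\bf Proof of Theorem \ref{thm1}.}
It is enough to count the triples with $z\geq C_0$, where $C_0\geq6^{132}$ is a sufficiently large absolute constant.

Let $S'$ be the set of primes in $S$ that are congruent to $1$ modulo $4$. For $p\in S'$, our fixed embedding sends $i$ into $\Z_p$. Given a triple satisfying \eqref{large}, put $e_p=\operatorname{ord}_p(z)$. By the remarks after \eqref{identities},
\begin{equation}\label{oddpart}
\prod_{p\in S'}p^{e_p}\geq\frac12z^{19/20}.
\end{equation}

Let $p\in S'$ divide $z$. Then $p^{e_p}$ divides $(y-ix)(y+ix)$ in $\Z_p$, and the two factors differ by a unit. So there is a sign $\sigma_p\in\{1,-1\}$ with
\begin{equation}\label{sign}
y\equiv\sigma_p\,ix\pmod{p^{e_p}}.
\end{equation}
The number $w-2\sigma_p\,ix$ is congruent to $-4\sigma_p\,ix$ modulo $p$, so it is a unit. The second identity in \eqref{identities} now gives
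\begin{equation}\label{square}
|3xz-2y+2\sigma_p\,ix|_p\leq p^{-2e_p}.
\end{equation}
If $p\in S'$ does not divide $z$, we put $\sigma_p=1$, and then \eqref{sign} and \eqref{square} hold trivially. There are at most $2^s$ sign vectors $(\sigma_p)_{p\in S'}$. We fix one and let $\mathcal B$ be the corresponding set of triples.

\smallskip
\noindent{\bf Step 1.} The vectors $\bx=(x,y,xz)$, for $(x,y,z)\in\mathcal B$, lie in at most $C_1^s$ planes through the origin, where $C_1$ is absolute.
\smallskip

These vectors are primitive, and $z\leq\|\bx\|\leq2z^{3/2}$. At the infinite place take the forms $X_1,X_2,X_3$. At $p\in S'$ take
$$
X_1,\qquad X_3,\qquad 3X_3-2X_2+2\sigma_p\,iX_1,
$$
whose determinant is a $p$-adic unit. By \eqref{sizes}, \eqref{oddpart} and \eqref{square}, the double product in Theorem \ref{subspace} is at most
$$
x^2yz\prod_{p\in S'}p^{-3e_p}\leq z^{5/2}\cdot8z^{-57/20}=8z^{-7/20}.
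$$
This is less than $\|\bx\|^{-1/5}$ if $C_0$ is large. The forms have coefficients in $\Q(i)$, and their heights are bounded by an absolute constant. Hence Theorem \ref{subspace} applies with $n=3$ and $\delta=1/5$, and it gives the assertion.

\smallskip
\noindent{\bf Step 2.} For each of these planes there is $B\geq C_0$ such that all the triples of $\mathcal B$ belonging to the plane, with at most one exception, satisfy $B\leq z\leq B^7$.
\smallskip

We may assume that at least two triples belong to the plane. Order them by the size of $z$, let $(x_1,y_1,z_1)$ and $(x_2,y_2,z_2)$ be the first two, and put $B=z_2$. The corresponding vectors are distinct, primitive and positive, so they are not proportional. Their cross product $(\alpha,\beta,\gamma)$ is a non-zero integer vector with $|\alpha|,|\beta|\leq B^3$. Every triple belonging to the plane satisfies
$$
\alpha x+\beta y+\gamma xz=0.
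$$
In particular $(\alpha,\beta)\neq(0,0)$. Modulo $z$ we obtain
$$
\alpha^2x^2\equiv\beta^2y^2\equiv-\beta^2x^2.
$$
Thus $z$ divides $\alpha^2+\beta^2$, and $z\leq2B^6\leq B^7$.

\smallskip
\noindent{\bf Step 3.} For every $B\geq C_0$, at most $2^{211s}$ triples of $\mathcal B$ satisfy $B\leq z\leq B^7$.
\smallskip

To such a triple attach the integers
$$
n_p=\Bigl\lfloor\frac{30\,s\,e_p\log p}{\log B}\Bigr\rfloor\qquad(p\in S').
$$
They are non-negative and their sum is at most $210s$. So there are at most $\binom{211s}{s}\leq2^{211s}$ possibilities for $(n_p)_{p\in S'}$.

Suppose that two distinct triples, with largest entries $z_1\leq z_2$, give the same integers $n_p$. Let $g=[\gcd(z_1,z_2)]_{S'}$. The triples have the same signs, so \eqref{sign} shows that $g$ divides $x_1y_2-x_2y_1$. For each $p\in S'$, the two values of $e_p\log p$ differ by less than $(\log B)/(30s)$. Hence, by \eqref{oddpart},
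$$
g\geq[z_2]_{S'}\,B^{-1/30}\geq\frac12z_2^{19/20-1/30}=\frac12z_2^{11/12}.
$$
Lemma \ref{gap} gives $g<3z_2^{10/11}$. Therefore $z_2^{1/132}<6$, contrary to $z_2\geq C_0$. This completes Step 3.

\smallskip
Altogether, at most $2^sC_1^s(1+2^{211s})$ triples with $z\geq C_0$ satisfy \eqref{large}. The constants $C_0$ and $C_1$ are absolute and effectively computable, so the theorem follows. \hfill$\Box$

\bigskip
\noindent{\bf Proof of Theorem \ref{thm2}.}
Suppose that infinitely many Markov numbers violate the inequality. Each is the largest entry of a Markov triple, so infinitely many triples satisfy \eqref{bad}. By Lemma \ref{degenerate}, infinitely many of them satisfy one equation $G(x,z)=0$ with $G\neq0$. This contradicts Lemma \ref{curves}.

Finally, if $3m-2$ or $3m+2$ has all its prime factors in $S$, then the $S$-part of $m(3m-2)(3m+2)$ is at least $m$. Taking $\varepsilon=1/4$, we see that this happens for only finitely many Markov numbers $m$. \hfill$\Box$

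\end{document}
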